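\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}{Question}

\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\Gnp}{\mathcal G(n,p)}
\newcommand{\bd}{\mathbf d}
\newcommand{\E}{\mathbb E}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\cl}{\mathrm{cl}}

\title{On Yuster's triangle packing conjectures in random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Delcourt, Kelly, and Postle proved that for $p\ge n^{-1/3+\eps}$ the random graph $\Gnp$ asymptotically almost surely has edge-disjoint triangles covering all but $O(n)$ edges. Yuster conjectured in 2007 that $p\ge(1+\eps)\sqrt{\log n/n}$ suffices. We prove this and find the sharp threshold, which is $\sqrt{\log n/(2n)}$. We also prove Yuster's conjecture on random $d$-regular graphs: subject to divisibility, they decompose into triangles once $d^2\ge(3/2+\eps)n\log n$. The proof bootstraps an approximate packing result along geometrically shrinking layers, and turns the outcome into an absorber by means of the Sauer--Shelah lemma.
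\end{abstract}

\section{Introduction}

A \emph{triangle packing} of a graph $G$, or just a \emph{packing}, is a set of edge-disjoint triangles in $G$. The uncovered edges form its \emph{leave}, and a packing with an empty leave is a \emph{decomposition}. A graph with a decomposition must be \emph{divisible}: its degrees are even and its number of edges is a multiple of three. Kirkman \cite{Kir} proved in 1847 that divisible complete graphs have decompositions. Keevash \cite{Kee} extended this to dense quasirandom graphs, and Delcourt and Postle \cite{DPNW} recently proved Nash-Williams' conjecture on graphs of large minimum degree. Much less is known about sparse graphs.

\subsection{Triangle packings in random graphs}

An edge of the binomial random graph $\Gnp$ lies in about $np^2$ triangles. If $np^2\to\infty$, then the nibble method \cite{FR} a.a.s.\footnote{Asymptotically almost surely, that is, with probability $1-o(1)$.} covers all but a vanishing proportion of the edges. The vertices of odd degree, on the other hand, only force a leave of linear size. In the random $d$-regular graph $\cG_{n,d}$ even this obstacle can be absent. Yuster \cite{Yus} made the following two conjectures, which we state as in \cite{DKP}.

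\begin{conjecture}[Yuster]\label{conj}
\begin{enumerate}[(a)]
\item If $p\ge(1+\eps)\sqrt{\log n/n}$, then $\Gnp$ a.a.s.\ has a packing whose leave has at most $3n$ edges.
\item If $d\gg\sqrt{n\log n}$ is even and $3\mid dn$, then $\cG_{n,d}$ a.a.s.\ has a decomposition.
\end{enumerate}
\end{conjecture}

Keevash's theorem gives (b) for $d\ge n^{1-c}$, where $c>0$ is small. The closest earlier result is due to Delcourt, Kelly, and Postle.

\begin{theorem}[\cite{DKP}]\label{thm:DKP}
Let $\eps>0$. If $p\ge n^{-1/3+\eps}$, then $\Gnp$ a.a.s.\ has a packing whose leave has at most $n+O(1)$ edges. If $d\ge n^{2/3+\eps}$ is even and $3\mid dn$, then $\cG_{n,d}$ a.a.s.\ has a decomposition.
\end{theorem}

The exponent $1/3$ comes from the density of their absorbers, which have bounded size. They conjecture that such absorbers cannot be made sparser. The fractional relaxation of the problem has been studied by Mahabaduge and Simkin \cite{MS} and by Joos and Smith \cite{JS}.

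\subsection{Our contribution}

We prove both parts of Conjecture \ref{conj}, by way of a theorem on random graphs with prescribed degrees. Let $\odd(G)$ be the number of vertices of odd degree in $G$.

\begin{theorem}\label{thm:main}
Let $\eps>0$ be a constant and $p\le\log^{-2}n$. Let $\bd=(d_1,\dots,d_n)$ be a graphic sequence with $|d_v-pn|\le pn\log^{-2}n$ for all $v$, and let $\Gamma$ be a uniformly random graph with degree sequence $\bd$.
\begin{enumerate}[(i)]
\item If $np^2\ge(1/2+\eps)\log n$, then $\Gamma$ a.a.s.\ has a packing whose leave has at most $\odd(\Gamma)/2+o(n)$ edges.
\item If $np^2\ge(3/2+\eps)\log n$, all $d_v$ are even and $3\mid\sum_v d_v$, then $\Gamma$ a.a.s.\ has a decomposition.
\end{enumerate}
\end{theorem}

Conditioned on its degrees, $\Gnp$ is uniformly distributed, and in the range of Theorem \ref{thm:main} its degrees a.a.s.\ satisfy the hypothesis. Larger densities are covered by Theorem \ref{thm:DKP}. This gives the following.

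\begin{corollary}\label{cor:main}
Let $\eps>0$ be a constant.
\begin{enumerate}[(a)]
\item If $np^2\ge(1/2+\eps)\log n$, then $\Gnp$ a.a.s.\ has a packing whose leave has at most $n+O(1)$ edges.
\item If $d^2\ge(3/2+\eps)n\log n$, $d$ is even and $3\mid dn$, then $\cG_{n,d}$ a.a.s.\ has a decomposition.
\end{enumerate}
\end{corollary}

The constant $1/2$ is smaller than conjectured, and it is best possible. The constant $3/2$ marks the point at which the last edges lying in no triangle disappear from $\Gnp$.

Our starting point is the bootstrapping argument of Nenadov and \v Skori\'c \cite{NS}, who considered vertex-disjoint tilings. They split a random graph into parts of geometrically decreasing size and apply an approximate theorem to each part together with the leftover of the previous one. The leftover then shrinks to the smallest scale at which the approximate theorem holds. We do this with edges in place of vertices, as is also done in iterative absorption \cite{KKO}, and reach a leave of maximum degree $O(\sqrt n)$. There are so few leaves of this size that a great many different graphs must have the same one. From this we extract absorbers, which are very large but sparse. We assemble them along the lines of refined absorption \cite{DKP,DP}. The replacement of edges by gadgets, and the reduction to divisible pieces of bounded size, are ideas taken from those papers.

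Section \ref{sec:boot} contains the bootstrapping and Section \ref{sec:abs} the absorber. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}. Section \ref{sec:lower} shows that part (i) is sharp, and Section \ref{sec:remarks} lists open problems.

\medskip\noindent
\textbf{Notation.} Graphs have vertex set $[n]$ unless stated otherwise, and are identified with their edge sets. Logarithms are natural, and
$$
p_*=\sqrt{\log n/n},\qquad \gamma=\log^{-2}n .
$$
An event holds \emph{w.o.p.}\ (with overwhelming probability) if it fails with probability $n^{-\omega(1)}$. A \emph{$\rho$-random} subset contains each element independently with probability $\rho$. A \emph{cherry on $uv$} is a path $uwv$, with \emph{ends} $u,v$ and \emph{apex} $w$. Whenever we \emph{choose} an object, we may use additional independent randomness. The inequalities of Chernoff, Freedman and Talagrand, Vizing's theorem and the Tutte--Berge formula are used in their textbook forms.

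\section{Bootstrapping an approximate packing}\label{sec:boot}

In the next two lemmas $U$ is an old leftover and $F$ is a set of pairs which are no longer available.

\begin{lemma}\label{lem:step}
There is a constant $C_0$ with the following property. Let $C_0n^{-1/2}\le\rho=o(1)$, and let $U\subseteq F$ be graphs with $\Delta(U)\le\rho n/100$ and $\Delta(F)=o(n)$. If $G\sim\cG(n,\rho)$, then w.o.p.\ $U\cup(G\setminus F)$ has a packing whose leave has maximum degree at most $\rho n/200$.
\end{lemma}

\begin{proof}
Let $\delta=10^{-4}$ and $u_x=\deg_U(x)/(\rho n)$, and let $\bar u$ be the average of the $u_x$. Define $a\in[0.3,1/3]$ by $1-2a-\bar u=(1+\delta)(a+\bar u)$. Put $\sigma_x=\rho(a+u_x)$ and $b=\sum_x\sigma_x$. We generate $G\setminus F$ by making each pair $xy\notin F$ an arc $x\to y$, an arc $y\to x$, or a \emph{base edge}, with probabilities $\sigma_x$, $\sigma_y$ and $\rho-\sigma_x-\sigma_y$. The edges of $U$ also count as base edges. By the choice of $a$, w.o.p.\ every vertex $x$ has $(1+\delta)b+o(b)$ base edges and $\sigma_xn+o(b)$ outgoing arcs, and for every $w\le n+1$ it receives $\sum_{v<w}\sigma_v+o(b)$ arcs from vertices $v<w$.

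We expose the base edges first. Then, for $w=1,\dots,n$, we expose the arcs leaving $w$ and choose a matching $M_w$ of unused base edges among their heads. Each edge of $M_w$ forms a triangle with $w$. Let $B_w$ be the graph of base edges which are unused before step $w$, and set
$$
b_w=\delta b+\sum_{v\ge w}\sigma_v,\qquad \Delta_w=(1-3\delta^2)b_w+6\delta^2b\le(1+6\delta)b_w .
$$
Every used base edge at $x$ consumes an arc entering $x$, so all degrees in $B_w$ are at least $b_w-o(b)$. We stop if $\Delta(B_w)>\Delta_w$.

Call $x\ne w$ \emph{available} at step $w$ if $wx$ is neither in $F$ nor already known to be an edge. Let $B'_w$ be the subgraph of $B_w$ induced by the available vertices. Given the past, the out-neighbourhood of $w$ can be coupled to contain a $\sigma_w$-random subset $S$ of these vertices. Delete from $B_w'[S]$ the vertices of degree above $(1+\delta^2/2)\sigma_w\Delta_w$, colour the remaining edges by Vizing's theorem, and pick a random colour class. Since $\sigma_w\Delta_w\ge\delta C_0^2/25$ and $C_0$ is large, Chernoff's inequality shows that each edge of $B'_w$ is picked with probability at least $(1-\delta^2)\sigma_w/\Delta_w$. Augmenting paths turn the colour class into a maximum matching $M_w$ of $B'_w[S]$ without uncovering any vertex. Thus, given the past,
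\begin{equation}\label{eq:cover}
(1-\delta^2)\,\sigma_w\deg_{B'_w}(x)/\Delta_w\le\Pr[M_w\text{ covers }x]\le\sigma_w .
\end{equation}

Each vertex is unavailable in $o(n)$ steps, and $\sigma_w/\Delta_w=O(1/n)$. Hence replacing $B_w'$ by $B_w$ changes the sum over $w$ of the left side of \eqref{eq:cover} by $o(b)$. By Freedman's inequality, w.o.p.\ the number of times $x$ is covered in any interval of steps is within $o(b)$ of the sum of the conditional probabilities.

Suppose that we stop at time $t\le n+1$ because $\deg_{B_t}(x)>\Delta_t$. Let $s<t$ be the last time with $\deg_{B_s}(x)\le(1-\delta^2)\Delta_s$; this inequality holds at time $1$. As $\Delta_w-\Delta_{w+1}=(1-3\delta^2)\sigma_w$, we get
$$
\deg_{B_t}(x)\le(1-\delta^2)\Delta_s-(1-\delta^2)^2\sum_{s<w<t}\sigma_w+o(b)\le\Delta_t-\delta^2\Delta_s+o(b)<\Delta_t ,
$$
a contradiction. So w.o.p.\ we never stop. At the end each vertex has at most $\Delta_{n+1}\le2\delta b$ unused base edges, and at most $\Delta_{n+1}-\delta b+o(b)\le\delta b$ unused incoming arcs.

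Summing \eqref{eq:cover} over $x$ gives $2\E|M_w|\ge(1-7\delta)\sigma_wn$. The matching number of $B'_w[S]$ is a $1$-Lipschitz function of $S$, and the value $k$ is certified by $2k$ vertices. By Talagrand's inequality, w.o.p.\ at most $9\delta\sigma_wn$ arcs leaving $w$ are unused. The leave therefore has maximum degree at most $12\delta\rho n$.
\end{proof}

The leave in Lemma \ref{lem:step} is small enough to serve as $U$ for a random graph of half the density. This allows us to bootstrap as in \cite{NS}.

\begin{lemma}\label{lem:boot}
Let $2C_0n^{-1/2}\le\rho=o(1)$, and let $U\subseteq F$ be graphs with $\Delta(U)\le\rho n/200$ and $\Delta(F)=o(n)$. If $G\sim\cG(n,\rho)$, then w.o.p.\ $U\cup(G\setminus F)$ has a packing whose leave has maximum degree at most $C_0\sqrt n$.
\end{lemma}

\begin{proof}
Define $\rho_i$ by $1-\rho_i=(1-\rho)^{2^{-i}}$, so that $\rho_{i+1}\ge\rho_i/2$. Let $k$ be maximal with $\rho_k\ge C_0n^{-1/2}$. Then $G$ is the union of independent binomial random graphs with densities $\rho_1,\dots,\rho_k,\rho_k$. Apply Lemma \ref{lem:step} to these layers in turn, taking the current leave as $U$ and adding the earlier layers to $F$. A layer of density $\rho_i$ leaves maximum degree at most $\rho_in/200\le\rho_{i+1}n/100$, as the next application requires. Finally, $\rho_k<2C_0n^{-1/2}$.
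\end{proof}

\section{Construction of an absorber}\label{sec:abs}

Throughout this section $\theta=\eta p_*$, where $\eta>0$ is an arbitrary constant. Constants which multiply $\theta$, whether explicit or not, never depend on $\eta$. Our aim is the following lemma.

\begin{lemma}\label{lem:absorber}
There is a constant $C$ and a coupling $X\subseteq G$ of $X\sim\cG(n,\theta)$ and $G\sim\cG(n,C\theta)$ such that a.a.s.\ there are edge-disjoint graphs $X'\subseteq X$ and $A\subseteq G$ with the following properties.
\begin{enumerate}[(a)]
\item All degrees of $X'$ are even, and $|X\setminus X'|\le\theta n^2\log^{-8}n$.
\item For every $Y\subseteq X'$, the graph $A\cup Y$ has a packing whose leave has at most $C(1+\odd(Y))$ edges. If $Y$ is divisible, then $A\cup Y$ has a decomposition.
\end{enumerate}
\end{lemma}

We say that a graph $R$ \emph{absorbs} a family $(D_i)_{i\in J}$ if the multigraph $R+\sum_{i\in I}D_i$ has a decomposition for every $I\subseteq J$. We first absorb random hexagons, then prescribed small divisible graphs, and finally subgraphs of $X$. Three known results are needed.

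\begin{theorem}[Pajor's form of the Sauer--Shelah lemma \cite{Paj}]\label{thm:pajor}
For every family $\mathcal A$ of subsets of a finite set, at least $|\mathcal A|$ sets $J$ are \emph{shattered}, in the sense that $\{I\cap J:I\in\mathcal A\}=2^J$.
\end{theorem}

\begin{theorem}[Marton \cite{Mar}]\label{thm:marton}
Let $\nu$ be a distribution on a product of at most $m$ finite sets, whose entropy is smaller by $D$ than that of the uniform distribution. Then the two can be coupled so that they differ in at most $\sqrt{mD/2}$ coordinates in expectation.
\end{theorem}

\begin{theorem}[\cite{BKLO}; see also {\cite[Theorem 1.4]{DP}}]\label{thm:finite}
For every divisible graph $D$ there is a graph $A$, in which $V(D)$ is an independent set, such that $A$ and $A\cup D$ both have decompositions.
\end{theorem}

The graphs in Theorem \ref{thm:finite} may be far too dense to appear in our random graph. Only their subdivisions will be embedded.

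\subsection{Embedding cherries}

A \emph{scheme} consists of $[n]$ and a set $Z$ of auxiliary vertices. The vertices of $[n]$ have level $0$, and those of $Z$ have positive integer levels. Each auxiliary vertex is either \emph{free}, or is the apex of one cherry whose two ends have lower levels. The edges of the scheme are the edges of these cherries. A scheme is \emph{$K$-bounded} if
\begin{itemize}
\item all levels are at most $K$, and $|Z|\le K\theta n^2$;
\item each vertex of $[n]$ is an end of at most $K\theta n$ cherries, and each vertex of $Z$ is an end of at most $K$;
\item there are at most $K$ cherries on each pair of vertices.
\end{itemize}
Let $\varphi$ fix $[n]$ and map the vertices of $Z$ independently and uniformly to $[n]$. Given a graph $G$, an edge of the scheme is \emph{sound} if its image is an edge of $G$ and is not the image of another edge of the scheme.

\begin{lemma}\label{lem:embed}
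For every $K$ there is $K'$ such that, for any $K$-bounded scheme, $\varphi$ can be coupled with $G\sim\cG(n,K'\theta)$ so that each edge is sound with probability $1-O(\log^{-1/2}n)$.
\end{lemma}

\begin{proof}
By a union bound, a given edge has the same image as another one with probability $O(\theta)$. Two vertices of a given cherry have the same image with probability $O(1/n)$. It remains to put the images into $G$. We use an independent layer of $G$ for each level.

Fix a level and condition on the lower ones. Let $U$ be the multigraph formed by the images of the pairs of ends of the cherries at this level, with loops omitted. For a suitable $K_1=K_1(K)$, Chernoff's inequality gives $\Delta(U)\le K_1\theta n$ w.o.p. If a pair has multiplicity above $K_1$, then it arises from eight cherries whose sets of auxiliary ends are non-empty and disjoint. This happens for some pair with probability $O(n^2\theta^8)=o(1/n)$. So assume that both bounds hold, and let $\rho=2K_1\theta$.

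For $w=1,\dots,n$, reveal the set $M$ of cherries whose apex is mapped to $w$. It is a $\lambda$-random subset of the multigraph $U_w\subseteq U$ of cherries not yet placed, where $\lambda=1/(n-w+1)$. A given cherry has $w>n-n/\sqrt{\log n}$ with probability $O(\log^{-1/2}n)$, so we may ignore such $w$. For all other $w$ we w.o.p.\ have $\lambda\Delta(U_w)\le\rho$. Note also that $\rho^2/\lambda=\Omega(\sqrt{\log n})$.

Let $T=T_0\cup V(M)$, where $T_0$ is an independent $\rho$-random subset of $[n]$. Let $\pi_x$ be the probability that $x\in T$, given $T\cap[x-1]$. Under the same conditioning, an edge $e=xy$ of $U_w$ lies in $M$ with probability $\lambda$ if $y>x$, and with probability $0$ if $y<x$ and $y\notin T$. If $y<x$ and $y\in T$, this probability is at most $\lambda/\rho$, because the events $e\in M$ and $y\in T_0$ are independent of $T\cap([x-1]\setminus\{y\})$. Hence
$$
\pi_x\le2\rho+(\lambda/\rho)\deg_{U_w}(x,T).
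$$
The last degree is bounded by a sum of independent variables, one for each vertex and each edge of $U_w$. Each is at most $2K_1$, and their total mean is at most $2\rho\Delta(U_w)\le2\rho^2/\lambda$. So $\pi_x\le5\rho$ with probability $1-\exp(-\Omega(\sqrt{\log n}))$, even if we condition on one given edge being in $M$.

Revealing $T$ one vertex at a time, we couple it with a $5\rho$-random set $S_w$, independent of the past, which contains every $x\in T$ with $\pi_x\le5\rho$. In the ignored cases take $S_w$ independently. Joining each $w$ to $S_w\setminus\{w\}$ gives the required layer, a binomial random graph of density at most $10\rho$.
\end{proof}

\subsection{Absorbing random hexagons}

A \emph{random hexagon at $v$} is a closed walk $x_1\dots x_6x_1$ with $x_1=v$ and with $x_2,\dots,x_6$ independent and uniform in $[n]$. The next lemma is the heart of the proof.

\begin{lemma}\label{lem:hex}
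There is a constant $C$ with the following property. Consider a family of independent random hexagons, at most $\theta n$ at each vertex, and an independent $G\sim\cG(n,C\theta)$. We can choose $R\subseteq G$ and a subfamily of \emph{accepted} hexagons which $R$ absorbs, so that each hexagon is accepted with probability $1-O(\log^{-1/10}n)$.
\end{lemma}

\begin{proof}
Let $h=\lceil4\theta n\rceil$, $\Lambda=[n]\times[h]$, $m=nh$ and $\delta=\log^{-1/5}n$. We build $R$ without looking at the given hexagons. For each $i=(v,j)\in\Lambda$ take a new independent random hexagon $B_i=x_1\dots x_6$ at $v$. Let $S_i$ consist of $B_i$ and the triangle $x_1x_3x_5$. Both $S_i$ and $S_i-B_i$ split into triangles.

The graphs $S_i$ lie in the image of a bounded scheme: make $x_3$ the apex of a cherry on $x_1$ and a free vertex, then add $x_5$, and then $x_2,x_4,x_6$. Couple this scheme with $G_1\sim\cG(n,K'\theta)$ by Lemma \ref{lem:embed}. Take an independent $G_2\sim\cG(n,400K'\theta)$, and let $G\supseteq G_1\cup G_2$. Let $E$ be the set of $i$ for which $S_i$ has an unsound edge, and let $F=\bigcup_{i\notin E}S_i\subseteq G_1$.

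\emph{A popular leave.} For $I\subseteq\Lambda\setminus E$ put $G_I=(G_2\setminus F)\cup\bigcup_{i\in I}B_i$. By Lemma \ref{lem:boot} and the inequalities of Markov and Chernoff, the following hold with probability $1-O(\log^{-1/4}n)$:
\begin{itemize}
\item $|E|\le m\log^{-1/4}n$, $|G_2|=O(m)$ and $|G_2\cap F|\le n^{3/2}$;
\item for at least half of the sets $I$, the graph $G_I$ has a packing whose leave has at most $C_0n^{3/2}=O(m\log^{-1/2}n)$ edges.
\end{itemize}
If they fail, put $R=J=\emptyset$. Otherwise there are only $e^{o(\delta m)}$ possible leaves, as $|F\cup G_2|=O(m)$. So one leave $L$ is shared by a family $\mathcal A$ of at least $2^me^{-\delta m}$ sets $I$. Let $J$ be uniformly random among the sets shattered by $\mathcal A$, and put
$$
R=\Big((G_2\setminus F)\cup\bigcup_{i\notin E\cup J}S_i\Big)\setminus L .
$$
Some member of $\mathcal A$ contains $J$, so $J\cap E=\emptyset$. Some member avoids $J$, so $L$ is disjoint from $B_i$ for $i\in J$. Given $J'\subseteq J$, take $I\in\mathcal A$ with $I\cap J=J'$. Then
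$$
R+\sum_{i\in J'}B_i=(G_I-L)+\sum_{i\in I\setminus J}(S_i-B_i)+\sum_{i\notin E\cup I\cup J}S_i ,
$$
and every term on the right has a decomposition. Thus $R$ absorbs $B_J=(B_i)_{i\in J}$.

\emph{The graph $R$ reveals little about $B_J$.} Let $\kappa$ record the set $E$, the subset $G_2\cap(F\cup L)$ of $G_2$, and the positions in $\Lambda\times[6]$ of the edges of $L\cap F$. In case of failure, $\kappa$ is a special symbol. Given $G_2$, there are at most $e^{\delta m}$ possible values of $\kappa$. The graph $R$ is determined by
$$
\Omega=(G_2,\kappa,J,B_{\Lambda\setminus J}).
$$
Hence $R$ absorbs \emph{every} family in the support of the conditional law $\nu_\Omega$ of $B_J$ given $\Omega$.

Write $\Ent$ for Shannon entropy. Theorem \ref{thm:pajor} gives
\begin{equation}\label{eq:entJ}
\Ent(J\mid B_\Lambda,G_2)\ge m\log2-2\delta m .
\end{equation}
Each hexagon is uniform on $n^5$ values, so
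\begin{align*}
\Ent(\kappa,J,B_\Lambda\mid G_2)&\ge5m\log n+m\log2-2\delta m,\\
\Ent(\kappa,J,B_{\Lambda\setminus J}\mid G_2)&\le\delta m+m\log2+5(m-\E|J|)\log n .
\end{align*}
Subtracting, we get $\Ent(B_J\mid\Omega)\ge5\,\E|J|\log n-3\delta m$. By Theorem \ref{thm:marton} and Jensen's inequality, $\nu_\Omega$ can be coupled with a family of independent random hexagons indexed by $J$ so that the expected number of disagreements, averaged over $\Omega$, is at most $2\sqrt\delta\,m$.

\emph{Placing the given hexagons.} Let $J_v=J\cap(\{v\}\times[h])$. At most $2^he^{-h/8}$ subsets of $[h]$ have size below $h/4$, so
$$
\Ent(J_v)\le(h+1)\log2-\Pr[|J_v|<h/4]\cdot h/8 .
$$
With \eqref{eq:entJ} and subadditivity, this yields $\sum_v\Pr[|J_v|<h/4]=O(\delta n)$.

Whenever $|J_v|\ge h/4$, place the given hexagons at $v$ on distinct random indices of $J_v$. Fill the rest of $J$ with new random hexagons. Draw a family from $\nu_\Omega$ through the above coupling, and accept the given hexagons which agree with it. These are absorbed by $R$. A given hexagon at $v$ is rejected with probability at most
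$$
\Pr[|J_v|<h/4]+\tfrac4h\,\E[\text{number of disagreements in }J_v].
$$
This bound does not depend on the given family, and its average over $v$ is $O(\sqrt\delta)$. Applying the whole procedure after a uniformly random relabelling of $[n]$ makes the average bound valid for every hexagon.
\end{proof}

\subsection{Absorbing prescribed graphs}

We reduce the failure probability by repetition. The graphs $R$ used in different attempts have to be edge-disjoint, so we need a substitute for independence.

\begin{lemma}\label{lem:decouple}
Let $6k\rho\le1$. Put each pair of $[n]$, independently, into at most one of the graphs $G_1,\dots,G_k$, choosing each with probability $\rho$. Then, for non-negative functions $f_j$,
$$
\E\prod_jf_j(G_j)\le\prod_j\big(\E f_j(G_j)^2\big)^{1/2}.
$$
\end{lemma}

\begin{proof}
We can integrate out one pair at a time, so it suffices to treat a single pair. By scaling and continuity, assume that $f_j$ equals $1$ if the pair is absent from $G_j$ and $1+x_j\ge0$ if it is present. Let $s=\sum x_j^2$ and $y_j=\rho(2x_j+x_j^2)\ge-\rho$. The square of the left side is
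$$
\Big(1+\rho\sum x_j\Big)^2\le1+\sum y_j-\rho s+k\rho^2s .
$$
Let $y^+$ and $y^-$ be the sums of the positive and of the negative parts of the $y_j$. The square of the right side is $\prod(1+y_j)\ge(1+y^+)(1-y^-)=1+\sum y_j-y^+y^-$. Now $y^+\le2\rho\sqrt{ks}+\rho s$ and $y^-\le\min\{2\rho\sqrt{ks},k\rho\}$. Hence $y^+y^-\le5k\rho^2s\le\rho s-k\rho^2s$.
\end{proof}

\begin{lemma}\label{lem:pieces}
For every $K$ there is $K'$ with the following property. Let $\mathcal D$ be an indexed family of non-empty divisible graphs with at most $K$ edges each. Suppose that every vertex lies in at most $K\theta n$ of them and every edge in at most $K$. Given $G\sim\cG(n,K'\theta)$, we can choose $A\subseteq G$ and a subfamily $\mathcal D'$ which $A$ absorbs, so that $\Pr[D\notin\mathcal D']\le\log^{-13}n$ for every $D\in\mathcal D$.
\end{lemma}

\begin{proof}
For each $D\in\mathcal D$ we define a gadget with its own auxiliary vertices. Put a cherry on each edge of $D$, and let $D^\circ$ be the union of these cherries. This graph is divisible. Let $A^\circ$ be given by Theorem \ref{thm:finite} for $D^\circ$, with its new vertices free, and fix decompositions $\mathcal Q_0$ of $A^\circ$ and $\mathcal Q_1$ of $A^\circ\cup D^\circ$. Now put a cherry on each edge of $A^\circ\cup D^\circ$. The \emph{gadget} consists of these cherries and $D^\circ$. The edges of $A^\circ$ do not belong to it.

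The cherries on the edges of a triangle in $\mathcal Q_0\cup\mathcal Q_1$ form a hexagon. The gadget splits into the hexagons of $\mathcal Q_0$ and one triangle for each edge of $D^\circ$. The gadget together with $D$ splits into the hexagons of $\mathcal Q_1$ and one triangle for each edge of $D$. Since $V(D)$ is independent in $A^\circ\cup D^\circ$, each hexagon has at most one vertex which is not auxiliary. Root it there, or at any vertex if there is none. Number the hexagons of each gadget by distinct elements of $[\ell]$, where $\ell=\ell(K)$.

The gadgets form a bounded scheme. Take $300$ independent copies $(\varphi_\tau,G_\tau)$ of the coupling in Lemma \ref{lem:embed}, called \emph{trials}. Independently, take edge-disjoint layers $G_{\tau,j}$ for $\tau\le300$ and $j\le\ell$ as in Lemma \ref{lem:decouple}, with density a large constant times $\theta$. For large $K'$ we can couple $G$ to contain all the layers $G_\tau$ and $G_{\tau,j}$.

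Fix $\tau$ and $j$, and condition on the images under $\varphi_\tau$ of the roots of the hexagons numbered $j$. These hexagons come from different gadgets, so their images are independent random hexagons. W.o.p.\ there are $O(\theta n)$ of them at each vertex. Apply Lemma \ref{lem:hex} to them, with $\theta$ increased by a constant factor, to get $R_{\tau,j}\subseteq G_{\tau,j}$. In the exceptional case, reject all of them and put $R_{\tau,j}=\emptyset$.

A trial \emph{succeeds} for $D$ if all edges of its gadget are sound and all its hexagons are accepted. Let $u_\tau$ indicate that some edge of the gadget is unsound in trial $\tau$. Let $f_{\tau,j}$ be the probability that its hexagon $j$ is rejected, given $\varphi_\tau$ and $G_{\tau,j}$. Expanding the product and applying Lemma \ref{lem:decouple}, we see that all trials fail with probability at most
$$
\E\prod_\tau\Big(u_\tau+\sum_jf_{\tau,j}\Big)\le\prod_\tau\E\Big(u_\tau+\sum_j\E[f_{\tau,j}\mid\varphi_\tau]^{1/2}\Big)=O(\log^{-15}n).
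$$
Moreover, with probability $1-O(\theta)$, in no trial $\tau$ does the image of the gadget meet a layer other than $G_\tau$.

Put $D$ into $\mathcal D'$ if this holds and some trial succeeds. Let $A$ consist of all the $R_{\tau,j}$ and one successful gadget for each $D\in\mathcal D'$. These graphs are pairwise edge-disjoint. The two ways of splitting a gadget show that $A$ absorbs $\mathcal D'$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:absorber}}

We build a network which cuts any $Y\subseteq X$, together with some spare paths, into small divisible pieces. It plays the role of a refiner in \cite{DP}. Each edge of $X$ will depend on only $O(\log^3n)$ pieces, so we can afford the failures in Lemma \ref{lem:pieces}.

\begin{proof}[Proof of Lemma \ref{lem:absorber}]
Let $\cl(D)\in\mathbb Z_2^n\times\mathbb Z_3$ record the degrees of $D$ modulo $2$ and $|D|$ modulo $3$. Thus $D$ is divisible exactly when $\cl(D)=0$. A \emph{token of type $uv$} is a trail with six edges from $u$ to $v$, and a \emph{token of type $*$} is a $4$-cycle. All tokens of type $t$ have the same class $\langle t\rangle$, and $6\langle t\rangle=0$. A single edge $uv$ has class $\langle uv\rangle+\langle*\rangle$. Also, $\langle uv\rangle$ is the sum of $\langle xy\rangle$ over the steps $xy$ of any walk from $u$ to $v$.

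\emph{Routes.} Let $s=\lfloor\sqrt n\rfloor$. Label the vertices $(i,a)$, where $i\in[s]$, $a\in[s_i]$ and $s\le s_i\le s+2$. A \emph{line} is either a row $(i,1),(i,2),\dots$ or the sequence $(1,1),(2,1),\dots,(s,1)$. We use only the following types: $*$, the pairs inside a line, and the pairs $\{(i,j),(j,i)\}$ for distinct $i,j\in[s]$. The type $*$ is \emph{terminal}, and so is each pair inside a line which contains the first vertex of that line. The terminal pairs form a spanning tree of depth two.

Every other type, and every edge of $X$, gets a \emph{route}. This is a walk with the same ends, in which trivial steps are omitted.
\begin{itemize}
\item In a line $c_1,c_2,\dots$, the type $c_ac_b$ with $a>b>1$ has route $c_a,c_{\lfloor b/2\rfloor},c_b$.
\item The type $\{(i,j),(j,i)\}$ has route $(i,j),(i,1),(j,1),(j,i)$.
\item An edge $\{(i,a),(j,b)\}$ of $X$ with $i\ne j$ has route $(i,a),(i,j),(j,i),(j,b)$. An edge of $X$ inside a row is its own route.
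\end{itemize}

\emph{The network.} There is a node for each type and a \emph{source} node for each edge of $X$. Sources and nodes of non-terminal types emit one \emph{wire} for each step of their route, labelled with that type. Each source also emits a wire of type $*$. The emitted wires of type $t$ are merged two at a time, along a balanced binary tree of further nodes and wires of type $t$. The last wire enters the node of $t$.

The network is acyclic, and each node meets at most four wires. From the type $c_ac_b$ we reach only pairs among $c_a$ and the vertices $c_{\lfloor b/2^i\rfloor}$. So a source reaches $O(\log^2n)$ types, and $O(\log^3n)$ nodes. A.a.s.\ $X$ has $O(\theta n)$ edges at each vertex and between any two rows, and we fix such an $X$. Each vertex lies on $O(\sqrt n)$ routes of types and on $O(\theta n)$ routes of edges. It therefore lies in the types of $O(\theta n)$ wires, and there are $O(\theta n^2)$ wires in total.

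\emph{Embedding.} Each wire is to carry six tokens of its type. A token of type $uv$ consists of three cherries linked at two free vertices. A token of type $*$ consists of two cherries on a pair of free vertices. This is a bounded scheme, and we apply Lemma \ref{lem:embed} to it $30$ times independently. Call a token \emph{present} if all its edges are sound in some attempt, and none of its images meets $X$ or the layer of another attempt. This has probability $1-O(\log^{-15}n)$. Fix one sound image of each present token. These images are edge-disjoint.

Consider a node all of whose wires carry six present tokens. Its \emph{pieces} are the non-empty divisible unions of some of these tokens and, for a source, possibly its edge of $X$. The layers w.o.p.\ have maximum degree $O(\theta n)$, so Lemma \ref{lem:pieces} applies to the family of all pieces. It gives $A_0$ and $\mathcal D'$, with $A_0$ inside one more independent layer. Call the node \emph{good} if all its pieces are in $\mathcal D'$ and the new layer avoids its tokens and its edge of $X$. Each node of the network is good with probability $1-O(\log^{-13}n)$.

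Let $X''$ be the set of edges of $X$ whose source is good and reaches only good nodes. By Markov's inequality, a.a.s.\ $|X\setminus X''|\le\theta n^2\log^{-9}n$. Deleting a suitable forest makes all degrees of $X''$ even, and gives a graph $X'$ as in (a). Keep only the sources of $X'$, the nodes they reach, and the wires leaving these nodes. Let $A$ consist of $A_0$ and the tokens on the kept wires. Take $C$ large enough for $G$ to contain $X$ and all the layers.

\emph{Absorbing $Y$.} Give the wires leaving the source of $e$ the value $1$ if $e\in Y$, and $0$ otherwise. At any other node, give each outgoing wire the sum of the incoming values modulo $6$. A wire with value $x\in\{0,\dots,5\}$ hands $x$ tokens to its head and the other $6-x$ to its tail. Each edge of $Y$ is handed to its source. By the definition of routes, every node other than those of terminal types receives a divisible graph.

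As $A_0$ absorbs all the pieces, we can cover all of $A\cup Y$ except the non-divisible graphs received by terminal nodes. Each of these has at most $30$ edges, and their classes add up to $\cl(Y)$. The terminal pairs concerned therefore form the unique subgraph of the tree with the same odd vertices as $Y$, which has at most $2\,\odd(Y)$ edges. The node of $*$ is concerned only if $3\nmid|Y|$. This proves (b).
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Let $\cG(\bd,F)$ be the uniform distribution on the graphs with degree sequence $\bd$ which are edge-disjoint from $F$. Call $(\bd,F)$ \emph{$\rho$-regular} if such graphs exist and
$$
n^{-1/2}\le\rho\le\gamma,\qquad\Delta(F)=O(\gamma n),\qquad d_v=(1+O(\gamma))\rho n\ \text{ for all }v.
$$
The first two lemmas let us treat $\cG(\bd,F)$ like a binomial random graph. They follow the switching and coupling arguments of \cite{DFRS,KV}.

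\begin{lemma}\label{lem:switch}
Let $(\bd,F)$ be $\rho$-regular and $\Gamma\sim\cG(\bd,F)$. Each pair outside $F$ is an edge with probability $(1+O(\gamma))\rho$. Moreover, $\Pr[S\subseteq\Gamma]\le(2\rho)^{|S|}$ whenever $|S|\le\log n$.
\end{lemma}

\begin{proof}
Fix $uv\notin F$. A switching replaces edges $uv,x_1y_1,x_2y_2$ on six distinct vertices by non-edges $vx_1,y_1x_2,y_2u$ outside $F$. Any set of $O(\gamma n)$ vertices meets an $O(\gamma)$ fraction of the edges. Hence every graph containing $uv$ admits $(1+O(\gamma))(\rho n^2)^2$ switchings. Choosing $x_1$, $y_2$ and then $y_1x_2$, we see that every other graph admits $(1+O(\gamma))(\rho n)^2\rho n^2$ inverse switchings. Double counting gives the first claim. For the second, condition on the edges of $S$ one at a time, moving each into $F$.
\end{proof}

\begin{lemma}\label{lem:process}
Let $(\bd,F)$ be $\rho$-regular. Then $\Gamma\sim\cG(\bd,F)$ can be generated by an increasing process $(\Gamma_t)_{0\le t\le\rho}$ such that the following hold for all $0\le s<t\le\rho-n^{-1/2}$.
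\begin{enumerate}[(a)]
\item Given the history up to time $t$, we have $\Gamma\setminus\Gamma_t\sim\cG(\bd-\deg_{\Gamma_t},F\cup\Gamma_t)$. W.o.p.\ this pair of parameters is $(\rho-t)$-regular.
\item The history in $(s,t]$ determines binomial random graphs $\Pi$ and $\Pi^+$, with densities $(1-O(\gamma))(t-s)$ and $O(\gamma(t-s))$. They are independent of each other and of the earlier history, and w.o.p.
$$
\Pi\setminus(F\cup\Gamma_s)\subseteq\Gamma_t\setminus\Gamma_s\subseteq\Pi\cup\Pi^+ .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let the edges of $\Gamma$ arrive at independent uniform times in $[0,\rho]$. Given the past, all completions of $\Gamma_t$ are equally likely. The remaining degrees are binomial, so w.o.p.\ they are as in (a) for all $t\le\rho-n^{-1/2}$ at once. The process is a Markov chain in which a pair $e\notin F\cup\Gamma_t$ arrives at rate $\Pr[e\in\Gamma\mid\Gamma_t]/(\rho-t)$. By Lemma \ref{lem:switch}, w.o.p.\ all these rates stay within $K\gamma$ of $1$, for some constant $K$.

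Realise the chain by giving each pair an independent unit Poisson process on $[0,\rho)\times[0,\infty)$. The pair arrives at the first point $(t,y)$ with $y$ at most its current rate. Let $\Pi$ consist of the pairs with a point in $(s,t]\times[0,1-K\gamma]$, and $\Pi^+$ of those with a point in $(s,t]\times(1-K\gamma,1+K\gamma]$.
\end{proof}

We also need to select disjoint cherries. The proof is the counting argument of Rosenfeld, as developed by Wanless and Wood \cite{WW}.

\begin{lemma}\label{lem:choice}
Suppose that each edge $e$ of a graph $U$ has a list of $\ell$ cherries on $e$, and that no edge lies in more than $\ell/8$ listed cherries. Then we can choose pairwise edge-disjoint cherries, one from each list, so that any $t$ given cherries are all chosen with probability at most $(2/\ell)^t$.
\end{lemma}

\begin{proof}
Let $N(S)$ count the valid choices for $S\subseteq U$. We show by induction on $|S|$ that $N(S+e)\ge\ell N(S)/2$ for $e\notin S$. Each cherry in the list of $e$ meets at most $\ell/4$ other listed cherries. If one of those belongs to $e'\in S$, then it occurs in at most $N(S-e')\le2N(S)/\ell$ choices for $S$. So each cherry in the list of $e$ extends at least half of the choices for $S$, as claimed. A uniformly random valid choice for $U$ now has the required property.
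\end{proof}

The proof of the theorem has four stages. We first set aside the absorber $A$ and the reserve $X'$. Next we bootstrap until the unexposed part of $\Gamma$ is only just above the threshold. A few pairs have too few cherries in $X'$, and in the third stage we use almost all of the remaining randomness to cover the edges on these pairs. Only this stage needs the constants $1/2$ and $3/2$. Finally we thin out the leave, cover it with cherries from $X'$, and absorb the rest of $X'$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\alpha=1/2$ in case (i) and $\alpha=3/2$ in case (ii), and assume $\eps<1$. Generate $\Gamma$ by Lemma \ref{lem:process} with $\rho=p$ and $F=\emptyset$. Put
$$
\zeta=(\log\log n)^{-1/3},\qquad p_1=\sqrt{\alpha+\eps/2}\;p_*,\qquad t_3=p-\zeta p_*,\qquad t_2=t_3-p_1 .
$$
Let $t_1=\eps_1p_*$, where the constant $\eps_1>0$ is so small that $t_2-t_1\ge1000t_1$. In each stage we condition on a typical outcome of the previous ones.

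\medskip\noindent
\textbf{Stage 1: the absorber.} Apply Lemma \ref{lem:absorber}, with $\theta=t_1/(2C)$, inside the graph $\Pi$ of the interval $(0,t_1]$. This gives $X$, $X'$ and $A$ in $\Gamma_{t_1}$. Call a pair \emph{poor} if it has fewer than $\theta^2n/2$ common neighbours in $X'$. A.a.s.\ only $n^{2-\Omega(1)}$ pairs have so few common neighbours in $X$. At most $2\Delta(X)|X\setminus X'|=O(n^2\log^{-7}n)$ further pairs are poor. Hence the set $W$ of vertices lying in more than $\gamma n$ poor pairs satisfies
$$
|W|\le n\log^{-3}n .
$$
Let $P$ consist of the poor pairs and all pairs meeting $W$. Every $x\notin W$ has $\deg_P(x)\le2\gamma n$.

\medskip\noindent
\textbf{Stage 2: bootstrapping.} Cut $(t_1,t_2]$ into intervals by repeatedly taking the first half of what remains, until the remainder has length between $t_1$ and $2t_1$. The remainder is the last interval. Start with the leave $\Gamma_{t_1}\setminus(A\cup X')$, which has maximum degree at most $2t_1n$. For each interval $(s,t]$ in turn, apply Lemma \ref{lem:boot} to the current leave and $\Pi$, with $F=\Gamma_s$. Add the other edges which arrived in $(s,t]$ to the leave. They lie in $\Pi^+$, so the new leave has maximum degree $O(\sqrt n+\gamma(t-s)n)$, which is small enough for the next interval. In the end we have a packing of $\Gamma_{t_2}\setminus(A\cup X')$ whose leave $U_0$ has maximum degree $O(\sqrt n)$.

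\medskip\noindent
\textbf{Stage 3: the edges in $P$.} Let $F$ consist of $\Gamma_{t_2}$, the poor pairs disjoint from $W$, and the pairs inside $W$. Then $\Delta(F)=O(\gamma n)$. Let $\Pi$ and $\Pi^+$ belong to $(t_2,t_3]$, and put
$$
H=\Pi\setminus F,\qquad U_1=U_0\cup\Pi^+\cup(\Pi\cap F),\qquad U_2=(\Gamma\setminus\Gamma_{t_3})\cap P .
$$
We expose $U_2$ now, but nothing else after time $t_3$. The graph $U_1$ is independent of $H$, and w.o.p.\ $\Delta(U_1)=O(\sqrt n)$. Given the history up to $t_3$, Lemma \ref{lem:switch} gives
\begin{equation}\label{eq:spread}
\Pr[S\subseteq U_2]\le(2\zeta p_*)^{|S|}\qquad\text{for }|S|\le\log n .
\end{equation}
Let $U$ consist of $U_2$ and the uncovered edges of $\Gamma_{t_3}\setminus(A\cup X'\cup H)$. Thus $U\subseteq U_1\cup U_2$. We shall cover $U$ by cherries of $H$, then cover the edges of $H$ at $W$, and then pack the rest of $H$.

Let $\ell=\lceil\beta\log n\rceil$. Here $\beta>0$ is a constant so small that a binomial variable with mean $(1+o(1))np_1^2$ is below $\ell$ with probability at most $n^{-\alpha-\eps/4}$.

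\emph{Covering $U$.} Discard the edges of $U$ whose ends have fewer than $\ell$ common neighbours in $H$. The expected number of these is
\begin{equation}\label{eq:weak}
O(p_*n^{2-\alpha-\eps/4})=o(n^{3/2-\alpha}).
\end{equation}
So a.a.s.\ there are $o(n)$ of them in case (i), and none in case (ii). Give every other edge of $U$ a list of $\ell$ cherries in $H$.

A listed cherry containing $xy\in H$ corresponds to a vertex $z$ with $xz\in U$ and $yz\in H$, or the same with $x$ and $y$ exchanged. The number of such $z$ with $xz\in U_1$ is binomial with mean $O(\sqrt{\log n})$. The number of $z$ with $xz\in P$ and $yz\in H$ is w.o.p.\ $O(\gamma p_*n)$ if $x\notin W$, and $O(p_*n)$ if $x\in W$. By \eqref{eq:spread}, $k\le\log n$ of the latter have $xz\in U_2$ with probability at most $1/k!$ and $O(\zeta\log n)^k/k!$, respectively. Hence a.a.s.\ every edge of $H$ lies in $o(\log n)$ listed cherries, and every edge of $H-W$ lies in $O(\log n/\log\log n)$ of them.

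Cover $U$ by Lemma \ref{lem:choice}, and call the edges of the chosen cherries \emph{used}. Out of $k$ given cherries, at least $t$ are chosen with probability at most $(2ek/(t\ell))^t$. Thus, for a set $S\subseteq H$ fixed before this choice, w.o.p.
\begin{enumerate}[(U1)]
\item if $|S|\ge\ell$, then $o(|S|)$ edges of $S$ are used;
\item if $S\subseteq H-W$ and $|S|=O(p_*n)$, then $O(p_*n/\log\log n)$ edges of $S$ are used.
\end{enumerate}

\emph{Covering the edges at $W$.} Fix $v\in W$. Its neighbourhood in $H$ is disjoint from $W$ and has size $N=(1+o(1))p_1n$. Call a pair in this neighbourhood \emph{eligible} if it is not in $F$ and has no other common $H$-neighbour in $W$. W.o.p.\ each vertex $x$ has $O(p_*n\log^{-3}n)$ neighbours in $W\setminus\{v\}$, and these have $O(\gamma n)$ neighbours in total. That set does not depend on the edges at $v$. So w.o.p.\ each $x\in N_H(v)$ lies in $o(N)$ pairs of $N_H(v)$ which are not eligible.

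Let $L_v$ be the graph on $N_H(v)$ formed by the eligible pairs in $H$. The graphs $L_v$ are edge-disjoint. Given the edges at $W$, the eligible pairs are present independently with probability $(1+o(1))p_1$. Let $r_v$ be the number of vertices of degree below $\ell$ in $L_v$. Then $\E\sum_vr_v$ obeys the bound \eqref{eq:weak}. For a small constant $\sigma>0$, a.a.s.\ every $L_v$ also satisfies the following.
\begin{enumerate}[(L1)]
\item For $1\le k\le\sigma N$, any $k$ vertices span fewer than $k\ell/8$ edges.
\item There are $O(N\log n)$ edges, and $\Omega(N\log n)$ between any two disjoint sets of size at least $\sigma N/10$.
\end{enumerate}
Indeed, (L1) fails with probability at most $\sum_k\big(N(12e\sigma/\beta)^{\ell/8}\big)^k=o(1/n)$. Property (L2) follows from Chernoff's inequality and a union bound over $4^N$ pairs of sets.

Obtain $L'_v$ from $L_v$ by deleting the used edges and the vertices $x$ for which $vx$ is used. Apply (U1) to the edges at $v$, to $L_v$, and to the sets $\{xy,vy:y\in N_{L_v}(x)\}$. We see that $L'_v$ has $(1-o(1))N$ vertices, that all but $r_v$ of them have degree at least $\ell/2$, and that any two disjoint sets of at least $\sigma N/10$ of them are joined by an edge.

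We claim that $L_v'$ has a matching missing at most $2r_v+1$ vertices. If not, the Tutte--Berge formula gives a set $S$ such that $L'_v-S$ has at least $|S|+2r_v+2$ components. One vertex from each component gives an independent set, so $|S|\le\sigma N/5$. The components cannot be split into two groups with at least $\sigma N/10$ vertices each. Hence the union $T$ of all but a largest one satisfies
$$
|S|+2r_v<|T|<\sigma N/10 .
$$
But then $S\cup T$ spans at least $(|T|-r_v)\ell/4\ge|S\cup T|\ell/8$ edges, contradicting (L1).

Each edge of the matching forms a triangle with $v$. Take these triangles, and discard the edges from $v$ to the unmatched vertices of $L'_v$. In case (i) this discards $o(n)$ edges in total. In case (ii) we have $r_v=0$. Moreover, the vertices of $L'_v$ correspond to all the uncovered edges at $v$ outside $A\cup X'$. Their number is even, since $\Gamma$, $A$ and $X'$ have even degrees. So nothing is discarded.

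\emph{Packing the rest of $H$.} By Lemma \ref{lem:boot}, w.o.p.\ $H-W$ has a packing $\mathcal P$ whose leave has maximum degree $O(\sqrt n)$. Regard $\mathcal P$ as fixed before the cherries were chosen. We keep those of its triangles which share no edge with the triangles taken above.

Let $x\notin W$. By (U2), $O(p_*n/\log\log n)$ triangles of $\mathcal P$ at $x$ contain a used edge. The matchings contain at most $\deg_H(x,W)=O(p_*n\log^{-3}n)$ edges at $x$. A matching edge opposite to $x$ in a triangle lies inside $N_H(x)\cap N_H(v)$ for some $v\in W$. All codegrees in $H$ are a.a.s.\ $O(\log n)$, so there are $O(|W|\log^2n)$ such pairs. They are determined by the edges at $W\cup\{x\}$, so w.o.p.\ $O(p_*n/\log n)$ of them lie in $H$. Consequently, the uncovered edges of $H-W$ form a graph $U^*$ with
$$
\Delta(U^*)=O(p_*n/\log\log n).
$$

\medskip\noindent
\textbf{Stage 4: using the reserve.} Apart from $A\cup X'$ and the discarded edges, it remains to cover $U^*$ and $\Gamma^*=(\Gamma\setminus\Gamma_{t_3})\setminus P$. Neither contains a poor pair.

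By \eqref{eq:spread} and factorial moments of order $\lfloor\log n\rfloor$, a.a.s.\ every $x\notin W$ has $\deg_{U_2}(x)\le100\gamma\zeta p_*n$. So, given everything exposed so far, $\Gamma^*\sim\cG(\bd^*,F^*)$ for a $\zeta p_*$-regular pair on $[n]\setminus W$, where $F^*=(\Gamma_{t_3}\cup P)-W$. By Lemma \ref{lem:process}, w.o.p.\ $\Gamma^*\supseteq G\setminus F^*$, where $G$ is a binomial random graph on $[n]\setminus W$ with density $\rho=\zeta p_*/3$.

Fix an orientation of the pairs of $[n]\setminus W$ outside $F^*$ in which any two vertices have at least $n/5$ common in-neighbours. A random orientation will do. Let $\lambda=\log\log n/\log n$. For each $w$, mark each edge of $U^*$ inside the out-neighbourhood of $w$ in $G\setminus F^*$ with probability $\lambda$. Say that $w$ \emph{serves} a marked edge if no adjacent edge is marked for $w$. These experiments are independent for different $w$. We cover each served edge by a triangle with one vertex serving it. These triangles are edge-disjoint.

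A common in-neighbour of the ends of an edge serves it with probability at least
$$
\lambda\rho^2\big(1-2\lambda\rho\Delta(U^*)\big)=(1-o(1))\lambda\rho^2 .
$$
A vertex serves two given edges with probability at most $(\lambda\rho^2)^2$. By inclusion--exclusion and independence, $k=O(\log n)$ given edges of $U^*$ all remain uncovered with probability at most
\begin{equation}\label{eq:thin}
\exp(-k\lambda\rho^2n/6)=\exp\big(-k(\log\log n)^{1/3}/54\big).
\end{equation}

Let $U^{**}$ be the uncovered part of $U^*\cup\Gamma^*$. Give each of its edges a list of $\lceil\theta^2n/2\rceil=\Theta(\log n)$ cherries in $X'$. An edge of $X'$ forms cherries in $X'$ on $O(p_*n)$ pairs. By Lemma \ref{lem:switch}, w.o.p.\ $o(\log n)$ of these pairs lie in $\Gamma^*$. A.a.s., for every edge of $X'$, only $O(\log n)$ of them lie in $H$. By \eqref{eq:thin} and a union bound over subsets, w.o.p.\ $o(\log n)$ of those lie in $U^{**}$. So Lemma \ref{lem:choice} applies, and we cover all of $U^{**}$.

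Let $Y$ be the uncovered part of $X'$. Every edge outside $A\cup Y$ has now been covered or discarded. In case (ii) nothing was discarded. As $\Gamma$ and $A$ are divisible, so is $Y$, and Lemma \ref{lem:absorber} completes the decomposition.

In case (i) we discarded $o(n)$ edges, so $\odd(Y)\le\odd(\Gamma)+o(n)$. Let $M$ be a maximal matching of $Y$ among its odd vertices. The unmatched odd vertices are independent in $Y$. Now $|X\setminus Y|=o(\theta n^2)$, whereas a.a.s.\ every set of $\Omega(n)$ vertices spans $\Omega(\theta n^2)$ edges of $X$. Hence $\odd(Y\setminus M)=o(n)$. Discard $M$ and apply Lemma \ref{lem:absorber} to $Y\setminus M$. The final leave has at most $\odd(\Gamma)/2+o(n)$ edges.
\end{proof}

\section{A lower bound on the size of the leave}\label{sec:lower}

Two standard second moment calculations show that Theorem \ref{thm:main}(i) is tight for $\Gnp$, both in the size of the leave and in the range of $p$.

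\begin{lemma}\label{lem:lower}
Let $\eps>0$ and $1/n\ll p\le1/2$. A.a.s.\ every packing of $\Gnp$ leaves at least $(1/4-o(1))n$ edges. If $np^2\le(1/2-\eps)\log n$, then a.a.s.\ every packing leaves $\omega(n)$ edges.
\end{lemma}

\begin{proof}
The signs $(-1)^{\deg(v)}$ have mean $(1-2p)^{n-1}=o(1)$, and their pairwise products have mean $(1-2p)^{2n-4}=o(1)$. So a.a.s.\ $(1/2+o(1))n$ vertices have odd degree, and each of them meets the leave.

For the second claim, a pair is an edge in no triangle with probability $\pi=p(1-p^2)^{n-2}$, and $\binom n2\pi=\omega(n)$. Two disjoint pairs both have this property with probability at most $p^2(1-p^2)^{2n-8}$. For intersecting pairs the bound is $p^2(1-2p^2+p^3)^{n-3}$. Both bounds are $(1+o(1))\pi^2$, so Chebyshev's inequality applies.
\end{proof}

\begin{corollary}
If $np^2\ge(1/2+\eps)\log n$ and $p\le\log^{-2}n$, then the smallest leave of a packing of $\Gnp$ a.a.s.\ has $(1/4+o(1))n$ edges.
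\end{corollary}

\section{Concluding remarks}\label{sec:remarks}

We have shown that, as $p$ passes $\sqrt{\log n/(2n)}$, the smallest leave of a triangle packing of $\Gnp$ drops to the size dictated by parity. Bootstrapping was used in two ways: to shrink the leave itself, and to make leaves rare enough for the pigeonhole argument in Lemma \ref{lem:hex}. That argument does not seem to be specific to triangles. Our treatment of the set $W$ is, since it rests on the Tutte--Berge formula. The count of edges lying in no clique suggests the following.

\begin{question}
Let $q\ge4$, and suppose that $\binom{n-2}{q-2}p^{\binom q2-1}\ge\big(\frac{q-1}{q+1}+\eps\big)\log n$. Does $\Gnp$ a.a.s.\ have edge-disjoint copies of $K_q$ covering all but $O(n)$ edges?
\end{question}

The popular leave in Lemma \ref{lem:hex} is found among exponentially many candidates, so the proof gives no efficient algorithm.

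\begin{question}
For $p=n^{-1/2+o(1)}$ above the threshold, can a triangle packing of $\Gnp$ with a leave of size $O(n)$ a.a.s.\ be found in polynomial time?
\end{question}

\end{document}
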